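\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rank}{Rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\En}{\mathsf H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sandpile groups of uniform random regular graphs]{The distribution of sandpile groups of uniform random regular graphs of any degree}
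\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limiting distribution of the Sylow subgroups of the sandpile group of a uniform random simple $d$-regular graph on $n$ vertices, together with their canonical pairing. The result holds uniformly for $3\le d\le n-4$, and this range is optimal. The limit is the distribution of Clancy, Kaplan, Leake, Payne and Wood, except at the prime $2$ for even $d$, where it depends on the parity of $n$. For directed graphs we obtain the Cohen--Lenstra distribution in the same range. M\'esz\'aros had found the distribution of the group for multigraphs built from independent matchings or permutations.

It follows that the adjacency matrix is invertible with high probability throughout this range. This completes the answer to a question of Costello and Vu.
\end{abstract}

\maketitle

\section{Introduction}

We work with two models. For $nd$ even, $G_{n,d}$ is a uniform random simple $d$-regular graph on $[n]=\{1,\dots,n\}$. The digraph $\vec G_{n,d}$ is uniform among the digraphs on $[n]$ without loops or parallel arcs in which all in-degrees and out-degrees are $d$. In both cases $A$ is the adjacency matrix. Deleting the last row and column of the Laplacian $L=dI-A$ gives a matrix $\Delta$, whose cokernel $\Gamma$ is the \emph{sandpile group}.

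Fix a finite set $\cP$ of primes. A rational matrix is \emph{$\cP$-integral} if no prime of $\cP$ divides a denominator. For such an $n\times n$ matrix let $\cok_\cP M=\bigoplus_{p\in\cP}\Z_p^n/M\Z_p^n$. If $M$ is symmetric and nonsingular, this group carries the perfect symmetric pairing $(x,y)\mapsto x^\top M^{-1}y$, with values in $\bigoplus_{p}\mathbb Q_p/\Z_p\subset\mathbb Q/\Z$. When $\Gamma$ is finite, $\Gamma_\cP=\cok_\cP\Delta$ is the sum of its $p$-Sylow subgroups for $p\in\cP$.

Throughout, $H$ is a fixed finite abelian group whose order has all its prime factors in $\cP$, and $\phi$ is a perfect symmetric pairing on $H$. Put
\[
\mu(H,\phi)=\frac1{|H|\,|\Aut(H,\phi)|}\prod_{p\in\cP}\prod_{i=0}^\infty(1-p^{-2i-1}).
\]
Let $\Rank_2H$ be the rank of the $2$-Sylow subgroup of $H$, and put
\[
\mu_\tau(H,\phi)=\begin{cases}2^{\Rank_2H}\mu(H,\phi)&\text{if }\Rank_2H\equiv\tau\pmod 2,\\0&\text{otherwise.}\end{cases}
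\]
We prove the next two theorems.

\begin{theorem}\label{und}
For the sandpile group of $G_{n,d}$ with its pairing,
\[
\P\big(\Gamma_\cP\simeq(H,\phi)\big)=o(1)+\begin{cases}\mu_{n-1}(H,\phi)&\text{if $d$ is even and }2\in\cP,\\ \mu(H,\phi)&\text{otherwise,}\end{cases}
\]
as $n\to\infty$, uniformly in $3\le d\le n-4$ with $nd$ even.
\end{theorem}

\begin{theorem}\label{dir}
For the sandpile group of $\vec G_{n,d}$, uniformly in $3\le d\le n-4$,
\begin{equation}\label{CL}
\lim_{n\to\infty}\P(\Gamma_\cP\simeq H)=\frac1{|\Aut(H)|}\prod_{p\in\cP}\prod_{i=1}^\infty(1-p^{-i}).
\end{equation}
\end{theorem}

The law \eqref{CL} is that of Cohen and Lenstra \cite{CL}. The law $\mu$ was proposed for random graphs by Clancy, Kaplan, Leake, Payne and Wood \cite{CKLPW}. For dense Erd\H os--R\'enyi graphs it was established by Wood \cite{Wood} for the group, and by Hodges \cite{Hodges} for the group with its pairing.

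The closest earlier work is by M\'esz\'aros \cite{Mes}. He determined the law of the group, without the pairing, for the union of $d\ge3$ independent perfect matchings (so $n$ is even) and for the union of $d$ independent permutations. His theorems do not give the law in the uniform model. Even for fixed $d$, contiguity only transfers events whose probability tends to $0$ or $1$. For growing $d$, his argument relies on the independence of the summands.

The law $\mu_1$ on groups appears in \cite{Mes}. Odd $n$ brings in the different law $\mu_0$. For instance, when $n$ is odd, $G_{n,d}$ has an odd number of spanning trees with probability tending to $\prod_{i\ge0}(1-2^{-2i-1})=0.419\ldots$. As laws on $2$-groups, $\mu_0$ and $\mu_1$ have the same moments, as shown by Fulman, Kaplan, Singhal and Warnaar \cite{FKSW}.

The range of $d$ cannot be enlarged in either theorem. For $d\le2$, the corank of $L$ modulo $2$ is at least the number of components of the graph or, for $\vec G_{n,2}$, of the bipartite graph with biadjacency matrix $A$. These numbers tend to infinity in probability. For even $n$, complementation changes $L$ modulo $2$ by a matrix of rank one. So along even $n$, the $2$-rank of $\Gamma$ diverges whenever $d\le2$ or $d\ge n-3$.

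Both theorems come from a result on arbitrary deterministic shifts $M=A+D$. Let $\one$ be the all-ones vector, and note that $M\one$, $M^\top\one$ and the diagonal vector $\diag M$ are not random. A symmetric $M$ has \emph{even type} if $2\in\cP$ and $\diag M$ is congruent to $0$ or to $M\one$ modulo $2$.

\begin{theorem}\label{gen}
Let $D$ be a deterministic $\cP$-integral matrix and $M=A+D$. Assume that $M\one$ and $M^\top\one$ are nonzero modulo every $p\in\cP$. The following hold as $n\to\infty$, uniformly in $D$ and in $3\le d\le n-4$.
\begin{enumerate}[(i)]
\item For $G_{n,d}$ and symmetric $D$, the probability that $\cok_\cP M\simeq(H,\phi)$ is $\mu_{n+\tr D}(H,\phi)+o(1)$ if $M$ has even type, and $\mu(H,\phi)+o(1)$ otherwise.
\item For $\vec G_{n,d}$, the probability that $\cok_\cP M\simeq H$ tends to the right side of \eqref{CL}.
\end{enumerate}
\end{theorem}

The case $D=0$ describes the cokernel of $A$ at primes not dividing $d$, which Nguyen and Wood \cite{NW1} studied using the mixing results of \cite{Mes}. Theorem \ref{gen} also has a consequence over the reals.

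\begin{theorem}\label{inv}
In both models, $\P(\det A=0)\to0$ uniformly in $3\le d\le n-4$.
\end{theorem}

Costello and Vu \cite[Question 10.1]{CV} asked for which $d$ the adjacency matrix of $G_{n,d}$ is invertible with high probability; see also \cite[Conjecture 5.1]{Vu}. Fixed $d\ge3$ was settled in \cite{Huang,Mes,NW1}. Results on local eigenvalue statistics concern ranges in which $d$ is at least polylogarithmic \cite{LSY,BH}, and for $d/n$ bounded away from $0$ and $1$ there is an exponential bound \cite{SWYY}. We know of no earlier result for undirected graphs of slowly growing degree. For digraphs with loops allowed, see \cite{Cook,LLTTY1,Huang}. The remaining undirected degrees are elementary. The matrix is invertible for $d=1,n-1$ and singular for $d=0,n-2$. For $d=2$ and $d=n-3$ it is singular with high probability, because of a cycle of length divisible by $4$ in the graph, or by $3$ in its complement.

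Our proof computes no moments. A bounded number of random switchings almost preserves the uniform measure and changes $M$ by a matrix of bounded rank. We show that two rounds of switchings replace the cokernel by that of a nearly Haar-distributed $p$-adic matrix. The input is that the solutions of certain linear systems are equidistributed along the edges. This needs only crude probability estimates, which is why all degrees can be treated. We obtain no rate of convergence, and $\cP$ has to be finite. In particular we do not determine the probability that $\Gamma$ is cyclic, which is known for Erd\H os--R\'enyi graphs \cite{NW2}.

We use two known facts about Haar matrices, both with $\cP=\{p\}$ and $\ell\to\infty$. For a Haar-uniform $\ell\times\ell$ matrix over $\Z_p$, the probability that the cokernel is $H$ tends to the right side of \eqref{CL} \cite{FW}. For a Haar-uniform symmetric one, the probability that the cokernel with its pairing is $(H,\phi)$ tends to $\mu(H,\phi)$ \cite[Theorem 2]{CKLPW}.

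Several ingredients have precedents. Moment-free approaches to matrices with independent entries are due to Maples \cite{Maples}, Shen \cite{Shen} and Lvov \cite{Lvov}. Switchings were used to control the corank of regular digraphs in \cite{LLTTY2}. He and Huang \cite{HH} combine transpositions with finite field estimates for compressions of the inverse, in order to bound singular values for fixed $d$. Our entropy count for fixed $d$ follows \cite{BS,Huang,Mes}, and the reshuffling of two columns in Section \ref{bounds} is adapted from Cook \cite{Cook}.

\medskip
\noindent\textbf{The structure of the paper.}
Section \ref{prel} introduces switchings and states the equidistribution theorem, which is proved in Section \ref{typ}. Section \ref{coker} compares $M$ with a Haar matrix. Section \ref{concl} finishes the undirected case and deduces the other theorems from Theorem \ref{gen}. Section \ref{directed} gives the changes for digraphs. Two lemmas on unlikely events are proved in Section \ref{bounds}.

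\section{Preliminaries}\label{prel}

Let $J$ be the all-ones matrix. The complement graph has adjacency matrix $J-I-A$, and $-M=(J-I-A)+(I-J-D)$. The hypotheses and the limits in Theorem \ref{gen} are unchanged when $M$ and $\phi$ are negated. So we may assume that
\[3\le d\le n/2.\]
To prove uniformity, we take an arbitrary sequence of triples $(n,d,D)$ with $n\to\infty$ and pass to a subsequence. Thus we assume that $d/n$ converges, that $d$ is constant or tends to infinity, and that the type of $M$ and, for even type, the parity of $n+\tr D$ do not change. We write \emph{whp} for ``with probability tending to $1$''. Saying that a random quantity is whp $o(1)$ means that it tends to $0$ in probability.

The three lemmas of this section hold in both models; for digraphs, an edge means an arc. The letter $V$ denotes a fixed finite abelian group.

\begin{definition}
A vector $q\in V^n$ is \emph{$\varepsilon$-spread} if for each nontrivial character $\chi$ of $V$, all level sets of $i\mapsto\chi(q_i)$ have size at most $(1-\varepsilon)n$.
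\end{definition}

Set $C_0=(32e^2)^2$ and $c_0=1/(eC_0)$. The next two lemmas are proved in Section \ref{bounds}.

\begin{lemma}\label{sparse}
Let $F_0$ be a set of $O(1)$ vertex-disjoint potential edges, with vertex set $T$. Let $y,w\in\F_p^n$, $S=\supp y$ and $t=d|S|$. If $0<t\le c_0n$ and $n$ is large, then
\[
\P(\text{all edges of $F_0$ are present and }Ay=w)\le(2d/n)^{|F_0|}\,n^{|S\cap T|}\,(C_0t/n)^{t/2}.
\]
\end{lemma}

\begin{lemma}\label{large}
Assume that $d\to\infty$, and fix $\varepsilon>0$.
\begin{enumerate}[(i)]
\item Uniformly over $\varepsilon$-spread $q\in V^n$ and $w\in V^n$, we have $\P(Aq=w)\le|V|^{-n}e^{o(n)}$.
\item For large $n$, if $y,w\in\F_p^n$ and $c_0n/d\le|\supp y|\le n/2$, then $\P(Ay=w)\le e^{-c_0n/1000}$.
\item Whp the maximum of $|f^\top(A-\frac dnJ)g|$ over $f,g\in\mathbb C^n$ with $\|f\|_\infty,\|g\|_\infty\le1$ is $o(nd)$.
\end{enumerate}
\end{lemma}

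An \emph{oriented edge} is a pair $(a,b)$ with $A_{ab}=1$. A \emph{switching} is a quadruple $\sigma=(a,b,a',b')$ of distinct vertices with $A_{ab}=A_{a'b'}=1$ and $A_{ab'}=A_{a'b}=0$. Performing it replaces the edges $ab,a'b'$ by $ab',a'b$. In terms of
\[u_\sigma=e_a-e_{a'},\qquad v_\sigma=e_{b'}-e_b,\]
it adds $u_\sigma v_\sigma^\top+v_\sigma u_\sigma^\top$ to $A$ in the undirected model, and $u_\sigma v_\sigma^\top$ in the directed one. Let $\Sigma$ be the set of switchings of $A$. \emph{Random switchings} are uniform elements of $\Sigma$, independent given $A$. The symbols $\E_\sigma$ and $\P_\sigma$ refer to one random switching, with everything else fixed. (The case $\Sigma=\emptyset$ is negligible by the next lemma.)

\begin{lemma}\label{sw}
Fix $k$, and let $\sigma_1,\dots,\sigma_k$ be random switchings.
\begin{enumerate}[(i)]
\item Whp $|\Sigma|=(1+o(1))d^2(n-d)^2\ge(nd)^2/5$, and the $\sigma_i$ are vertex-disjoint and miss any one prescribed vertex.
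\item If $d$ is constant, a random switching is $o(1)$-close in total variation to two independent uniform oriented edges. If $d\to\infty$, then whp, uniformly over functions with $\|f_i\|_\infty\le1$,
\[\E_\sigma f_1(a)f_2(b)f_3(a')f_4(b')=\prod_{i=1}^4\Big(\frac1n\sum_xf_i(x)\Big)+o(1).\]
\item Let $A^+$ be $A$ plus the increments of $\sigma_1,\dots,\sigma_k$. The laws of $(A,A^+)$ and $(A^+,A)$ are $o(1)$-close in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
Of the $(nd)^2$ pairs of oriented edges, at most $4nd^2+2nd^3$ are not switchings. For $d=o(n)$, this gives the size of $\Sigma$ and, with Lemma \ref{large}(iii), part (ii). If $d/n$ has a positive limit, consider
\[\sum_{a,b,a',b'}A_{ab}A_{a'b'}(1-A_{ab'})(1-A_{a'b})f_1(a)f_2(b)f_3(a')f_4(b').\]
We replace the four entries of $A$ by $d/n$, one at a time. Fixing the other two vertices and using Lemma \ref{large}(iii) shows that each replacement costs $o(n^4)$. Quadruples with a repeated vertex contribute $O(n^3)$. This again gives the size of $\Sigma$ and (ii). Each vertex lies in at most $4nd^2$ switchings, which gives the rest of (i).

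The number of vertex-disjoint $k$-tuples of switchings, divided by $(d(n-d))^{2k}$, is at most $4^k$ and tends to $1$ in probability. So it tends to $1$ in $L^1$. Hence the law of $(A,\sigma_1,\dots,\sigma_k)$ is $o(1)$-close to the uniform measure on all such tuples with disjoint switchings. Performing the switchings and replacing each $(a,b,a',b')$ by $(a,b',a',b)$ is an involution of this set. This proves (iii).
\end{proof}

From here until Section \ref{directed}, the graph is undirected unless stated otherwise, and $M$ is as in Theorem \ref{gen}(i). The following is the key step.

\begin{theorem}\label{equi}
Fix $k\ge0$, a finite quotient $\cR$ of $\Z$ whose order has all its prime factors in $\cP$, and an injective character $\psi$ of $(\cR,+)$. Let $T$ be the vertex set of $k$ random switchings. Whp the following hold, uniformly in the vectors involved.
\begin{enumerate}[(i)]
\item If $x,y\in\cR^n$ are not both zero, and $Mx$ and $My$ are supported on $T$, then $\E_\sigma\psi(u_\sigma^\top x+v_\sigma^\top y)=o(1)$.
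\item If $2\in\cP$ and $M$ does not have even type, then every $z\in\F_2^n$ with $Mz=\diag M$ satisfies $\P_\sigma(u_\sigma^\top z=0)=\frac12+o(1)$.
\end{enumerate}
\end{theorem}

\section{All the solutions are typical}\label{typ}

\subsection{Almost constant vectors}

\begin{lemma}\label{const}
For $p\in\cP$ there is an $\varepsilon>0$ with the following property. For any deterministic $w_0\in\F_p^n$, whp every nonconstant $x\in\F_p^n$ with $\supp(Mx-w_0)\subset T$ is $\varepsilon$-spread.
\end{lemma}

\begin{proof}
A counterexample has the form $x=c\one+y$, where $S=\supp y$ has size $1\le s\le\varepsilon n$. Outside $T$, the vector $Ay$ agrees with $w_0-cM\one-Dy$. So given $y$ and $T$, it lies in a deterministic set of at most $p^{4k+1}$ vectors.

First let $ds>c_0n$. For constant $d$, we exclude this by taking $\varepsilon\le c_0/d$. For $d\to\infty$, Lemma \ref{large}(ii) bounds the probability of such a counterexample by
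\[n^{4k}p^{4k+1}\sum_{s\le\varepsilon n}\binom nsp^se^{-c_0n/1000},\]
which is $o(1)$ for small $\varepsilon$.

Now let $ds\le c_0n$. We may assume that $|\Sigma|\ge(nd)^2/5$ and that the switchings are disjoint. There are at most $n^{4k}$ possible tuples of switchings. Each is chosen with conditional probability at most $5^k(nd)^{-2k}$, and only if the set $F_0$ of its $2k$ edges is present. Note that $n^{4k}\cdot5^k(nd)^{-2k}(2d/n)^{2k}=20^k$, and that
\[\sum_{|S|=s}n^{|S\cap T|}\le\sum_{i\le s}\binom{4k}i\frac{n^s}{(s-i)!}\le(1+s)^{4k}(en/s)^s.\]
The function $(C_0t/n)^{t/2}$ decreases on $(0,c_0n]$, and $ds\ge3s$. So by Lemma \ref{sparse}, the probability of a counterexample is at most
\[20^kp^{4k+1}\sum_{1\le s\le\varepsilon n}(1+s)^{4k}\Big(ep(3C_0)^{3/2}\sqrt{s/n}\Big)^s.\]
For small $\varepsilon$ the last bracket is at most $1/2$, and the sum tends to $0$ by dominated convergence.
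\end{proof}

\subsection{Spread vectors}

We write $\En$ for Shannon entropy. The Fourier argument in the next proof is from \cite[Section 4]{Mes}.

\begin{lemma}\label{ent}
Let $d\ge3$, let $X_1,\dots,X_d$ be $V$-valued random variables with sum $X_\Sigma$, and let $Z$ have finite range. Let $\pi$ be the average of the laws of the $X_i$, and set $\iota=\En(\pi)-\frac1d\sum_i\En(X_i\mid Z)$. Then $\iota\ge0$ and
\[\En(X_1,\dots,X_d\mid Z,X_\Sigma)\le(d-1)(\En(\pi)-\iota).\]
If the left side equals $(d-1)\En(\pi)$ and no nontrivial character is constant on the support of $\pi$, then each $X_i$ is uniform and independent of $Z$.
\end{lemma}

\begin{proof}
By strict concavity of entropy, $\iota\ge0$, with equality only if each $X_i$ has law $\pi$ and is independent of $Z$. Any one $X_l$ is determined by the others and $X_\Sigma$. So the left side is at most $\sum_{i\ne l}\En(X_i\mid Z)$, and averaging over $l$ gives the inequality.

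In the last statement we get $\iota=0$ and $\En(X_1,\dots,X_{d-1}\mid Z,X_\Sigma)=\sum_{i<d}\En(X_i)$. Thus $X_1,\dots,X_{d-1},X_\Sigma$ are independent. From $X_d=X_\Sigma-\sum_{i<d}X_i$ we obtain $|\hat\pi(\chi)|\le|\hat\pi(\chi)|^{d-1}$. For nontrivial $\chi$ we have $|\hat\pi(\chi)|<1$, so $\hat\pi(\chi)=0$.
\end{proof}

\begin{definition}
Given $A$, a vector $q\in V^n$ is \emph{$\eta$-typical} if for a random switching, the law of $(q_a,q_b,q_{a'},q_{b'})$ is within $\eta$ of the uniform law on $V^4$ in total variation.
\end{definition}

\begin{lemma}\label{spread}
Fix $\varepsilon,\eta>0$ and $k$. Let all prime factors of $|V|$ lie in $\cP$, and let $w_0\in V^n$ be deterministic. Whp every $\varepsilon$-spread $q\in V^n$ with $|\supp(Mq-w_0)|\le4k$ is $\eta$-typical.
\end{lemma}

\begin{proof}
For each $q$, the condition confines $Aq$ to a deterministic set of $n^{O(1)}$ vectors $w$.

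Suppose that $d\to\infty$. For some $c>0$, at most $|V|^ne^{-cn}$ vectors have an empirical law at distance more than $\eta/5$ from uniform. By Lemma \ref{large}(i), whp no spread vector among them satisfies the condition. The other vectors are $\eta$-typical by Lemma \ref{sw}(ii).

Suppose that $d$ is constant. We use the configuration model, in which $d$ numbered half-edges at each vertex are matched uniformly. The result is simple with probability bounded away from $0$, and is uniform given that it is simple \cite{Bol}. Label each half-edge by the value of $q$ at its other end. Let $\nu$ be the law of $(X_0,X_1,\dots,X_d)$, where $X_0$ is the value at a uniform vertex and $X_1,\dots,X_d$ are the labels there. Let $\mathcal N$ be the compact set of laws on $V^{d+1}$ with the following two properties. The law $\pi$ of $X_0$ is the average of the laws of $X_1,\dots,X_d$, and every level set of a nontrivial character has $\pi$-measure at most $1-\varepsilon$. Then $\nu\in\mathcal N$, and only $n^{O(1)}$ laws $\nu$ can occur.

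Fix $\nu$. By the entropy bound on multinomial coefficients, there are at most $e^{n\En(X_0)}$ choices of $q$. Given $q$ and $w$, there are at most $e^{n\En(X_1,\dots,X_d\mid X_0,X_\Sigma)}$ labellings. Let $\lambda$ be the average of the laws of $(X_0,X_i)$, $1\le i\le d$, and put $m_{gh}=nd\lambda(g,h)$. If some matching is consistent with a labelling, then $\lambda$ is symmetric. By Stirling's formula, the proportion of consistent matchings is then
\[\frac{\prod_{\{g,h\},\,g\ne h}m_{gh}!\ \prod_g(m_{gg}-1)!!}{(nd-1)!!}\le n^{O(1)}e^{-nd\En(\lambda)/2}.\]
Also $d\En(\lambda)\ge\sum_i\En(X_0,X_i)$ by concavity. So the expected number of solutions with law $\nu$ is at most $n^{O(1)}e^{n\Phi(\nu)}$, where
\[\Phi(\nu)=\En(X_0)+\En(X_1,\dots,X_d\mid X_0,X_\Sigma)-\frac12\sum_{i=1}^d\En(X_0,X_i).\]
Apply Lemma \ref{ent} with $Z=X_0$. The last sum is $d(2\En(\pi)-\iota)$, so $\Phi\le-(d/2-1)\iota\le0$ on $\mathcal N$. Moreover, $\Phi=0$ forces every $(X_0,X_i)$ to be uniform on $V^2$. By compactness, $\Phi$ is at most a negative constant wherever one of these pairs is at distance at least $\eta/3$ from uniform. Whp no solution has such a law, and Lemma \ref{sw}(ii) finishes the proof.
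\end{proof}

\subsection{The proof of Theorem \ref{equi}}

For (i), let $q_i=(x_i,y_i)$, and let $V\ne0$ be the subgroup of $\cR^2$ generated by the $q_i$. There are boundedly many possibilities for $V$. Every nontrivial character $\chi$ of $V$ has a power of some prime order $p$. This power corresponds to a surjection $\varphi:V\to\F_p$. The vector $\varphi(q)$ is nonzero, and $M\varphi(q)=\varphi(Mq)$ is supported on $T$. Whp $T$ misses a fixed coordinate at which $M\one\not\equiv0\pmod p$, and then $\varphi(q)$ is nonconstant. By Lemma \ref{const} it is $\varepsilon$-spread. The level sets of $\chi(q)$ refine those of $\varphi(q)$, so $q$ is $\varepsilon$-spread. By Lemma \ref{spread}, it is $\eta$-typical for any fixed $\eta$. Finally, $\psi(x_a-x_{a'}+y_{b'}-y_b)$ is a nontrivial character of $V^4$ evaluated at $(q_a,q_b,q_{a'},q_{b'})$. So its mean is at most $2\eta$ in absolute value.

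In (ii), the assumption says exactly that $z$ cannot be constant. Apply Lemmas \ref{const} and \ref{spread} with $V=\F_2$ and $w_0=\diag M$. \qed

\section{From typical vectors to the cokernel}\label{coker}

\subsection{Removing the invertible part}

We work over $\Z_p$ for $p\in\cP$. A bar denotes reduction modulo $p$, and the \emph{corank} of a matrix is that of its reduction. For symmetric matrices, we write $N\approx N'$ if they become congruent after adding invertible diagonal blocks. This relation preserves the corank and the cokernel with its pairing.

Let $(H_p,\phi_p)$ be the $p$-part of $(H,\phi)$. Choose $h$ with $p^hH_p=0$ for all $p\in\cP$, and set $m=2h+1$ and $\cR=\prod_{p\in\cP}\Z/p^m\Z$. Whether $\cok N\simeq(H_p,\phi_p)$ depends only on $N$ modulo $p^m$. Indeed, if it holds, then $p^hN^{-1}$ is integral. Any $N'\equiv N\pmod{p^m}$ is then $N(I+p^{h+1}E)$ with $E$ integral. So $N'$ has the same image as $N$, and $N'^{-1}-N^{-1}$ is integral.

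The following construction applies to any symmetric matrix; we describe it for $M$. Let $r$ be the corank. Choose an $n\times(n-r)$ matrix $B$ whose columns reduce to a basis of a complement of $\ker\bar M$. Then $B^\top MB$ is invertible. Let the columns of $K$ form a basis of $\ker(B^\top M)$, and set
\[Q=B(B^\top MB)^{-1}B^\top.\]
The matrix $(B\ K)$ is invertible, $\bar K$ spans $\ker\bar M$, $\bar Q$ has rank $n-r$, and $QMQ=Q$. Since $B^\top(MQ-I)=0$ and $K^\top(MQ-I)=-K^\top$, modulo any power of $p$ we have
\begin{equation}\label{solve}
K^\top w\equiv0\quad\Longrightarrow\quad MQw\equiv w.
\end{equation}
Changing basis by $(B\ K)$ and taking a Schur complement gives
\begin{equation}\label{schur}
\begin{pmatrix}M&X\\X^\top&Z\end{pmatrix}\approx\begin{pmatrix}K^\top MK&K^\top X\\X^\top K&Z-X^\top QX\end{pmatrix}.
\end{equation}
For $p=2$, we have $x^\top Mx\equiv x^\top\diag M\pmod 2$. Applying this to the columns of $Q$ and of $K$, and using \eqref{solve}, we get
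\begin{equation}\label{char}
\diag\bar Q=\bar Q\diag\bar M,\qquad\bar M\diag\bar Q=\diag\bar M.
\end{equation}

For our particular $M$, we take $\one$ as a column of $B$, which is possible because $\bar M\one\ne0$. By \emph{the even case} we mean that $p=2$ and $M$ has even type. Then $\diag\bar M=c\bar M\one$ with $c\in\F_2$, so \eqref{char} and $QM\one=\one$ give $\diag\bar Q=c\one$. The off-diagonal terms of $\tr(QM)$ come in equal pairs. Hence, in the even case,
\begin{equation}\label{even}
w^\top Qw\equiv0\ \text{ if }\one^\top w=0,\qquad n-r=\tr(QM)\equiv c\tr M\equiv\tr D\pmod2.
\end{equation}
Let $\cS_\ell$ be the group of symmetric $\ell\times\ell$ matrices over $\Z_p$, restricted in the even case to those with even diagonal.

\subsection{The corank is tight}

\begin{lemma}\label{tight}
For every fixed $r_1$, we have $\P(r\ge r_1+2)\le2(p+1)p^{-r_1}+o(1)$.
\end{lemma}

\begin{proof}
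Let $M^+=M+uv^\top+vu^\top$ come from one random switching, and let $r^+$ be its corank. Suppose that $\bar K^\top u$ and $\bar K^\top v$ are linearly independent. Multiplying $\bar M^+x=0$ by $\bar K^\top$ shows that $u^\top x=v^\top x=0$. So $\ker\bar M^+=\ker\bar M\cap u^\perp\cap v^\perp$, and $r^+=r-2$.

If $r\ge r_1$, then by Theorem \ref{equi}(i) over $\F_p$, the first $r_1$ coordinates of $\bar K^\top u$ and $\bar K^\top v$ are jointly asymptotically uniform. Therefore
\[\gamma:=\P(r\ge r_1,\ r^+\ne r-2)\le(p+1)p^{-r_1}+o(1).\]
By Lemma \ref{sw}(iii),
\[\P(r\ge r_1+2)\le\gamma+\P(r^+\ge r_1,\ r=r^++2)\le2\gamma+o(1).\qedhere\]
\end{proof}

\subsection{Two rounds of switchings}

Take $k+j$ random switchings of $A$. Let $W_1$ be the $n\times2k$ matrix with columns $u_{\sigma_1},v_{\sigma_1},\dots,u_{\sigma_k},v_{\sigma_k}$, and form $W_2$ in the same way from the last $j$ switchings. Let $\Theta=\Theta^{-1}$ denote a direct sum of copies of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. By Lemma \ref{sw}(iii), the laws of
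\[M_1=M+W_1\Theta W_1^\top\quad\text{and}\quad M_2=M_1+W_2\Theta W_2^\top\]
are both $o(1)$-close to the law of $M$. A Schur complement and \eqref{schur} give
\begin{equation}\label{M2}
M_2\approx\begin{pmatrix}M&W_1&W_2\\W_1^\top&-\Theta&0\\W_2^\top&0&-\Theta\end{pmatrix}\approx\begin{pmatrix}N&X\\X^\top&Z\end{pmatrix},
\end{equation}
where $Z=-\Theta-W_2^\top QW_2$ and
\[
N=\begin{pmatrix}K^\top MK&K^\top W_1\\W_1^\top K&-\Theta-W_1^\top QW_1\end{pmatrix},\qquad X=\begin{pmatrix}X_0\\X_1\end{pmatrix}=\begin{pmatrix}K^\top W_2\\-W_1^\top QW_2\end{pmatrix}.
\]
In the same way $N\approx M_1$. Let $r'$ be the corank of $N$. In the even case, $N$ and $Z$ have even diagonal by \eqref{even}. As alternating matrices have even rank, in that case
\begin{equation}\label{parity}
r'\equiv r\equiv n+\tr D\pmod2.
\end{equation}

These matrices depend on $p$. Let $\alpha$ record $N$ modulo $p^m$ for all $p\in\cP$, and let $\beta$ record $(X_0,Z)$ in the same way. By the Chinese remainder theorem, we may regard $Q$ and $X_1$ as matrices over $\cR$.

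\begin{lemma}\label{indep}
Fix $k,j,r_0$. Whp, if $r\le r_0$ for all $p\in\cP$, the conditional law of $(\alpha,\beta,X_1)$ given $A$ is $o(1)$-close to the one in which $X_1$ is replaced by an independent uniform matrix over $\cR$.
\end{lemma}

\begin{proof}
The variables take boundedly many values. So it is enough to show that for any values $\alpha_0,\beta_0$ and any nonzero $2k\times2j$ matrix $C$ over $\cR$, whp
\[\E\big[1_{\alpha=\alpha_0}1_{\beta=\beta_0}\,\psi(\tr C^\top W_1^\top QW_2)\bigm|A\big]=o(1).\]
Given $A$, the variable $\alpha$ depends only on $W_1$, and $\beta$ only on $W_2$. Let $(W_1',\alpha')$ be an independent copy of $(W_1,\alpha)$, and let $x_1,\dots,x_{2j}$ be the columns of $Q(W_1-W_1')C$. By Cauchy--Schwarz in $W_2$, the squared modulus of the expression above is at most
\begin{equation}\label{cs}
\E\Big[1_{\alpha=\alpha'}\prod_{i=1}^j\big|\E_\sigma\psi(u_\sigma^\top x_{2i-1}+v_\sigma^\top x_{2i})\big|\Bigm|A\Big].
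\end{equation}
If $\alpha=\alpha'$, then $K^\top(W_1-W_1')\equiv0\pmod{p^m}$ for each $p$. By \eqref{solve}, the vectors $Mx_i$ are then the columns of $(W_1-W_1')C$. These are supported on the vertices of $2k$ random switchings. Whp the switchings are disjoint, and then some $Mx_i$ is nonzero. By Theorem \ref{equi}(i), the corresponding factor of the product is whp $o(1)$. So \eqref{cs} has expectation $o(1)$.
\end{proof}

Call $N$ \emph{good} if $r,r'\le r_0$ and none of the following vectors is supported on the first $r$ coordinates:
\begin{enumerate}[(a)]
\item the nonzero vectors in $\ker\bar N$;
\item the solutions of $\bar N\zeta=\diag\bar N$, when $p=2$ and $M$ does not have even type.
\end{enumerate}
We have $\bar N(\xi,0)=(0,W_1^\top\bar K\xi)$ and, for $p=2$, $\diag\bar N=(0,W_1^\top\diag\bar Q)$. So a failure of (a) or (b) means that $W_1^\top$ annihilates a nonzero vector $\bar K\xi$, or a vector $z=\diag\bar Q+\bar K\xi$. By \eqref{char}, such a $z$ satisfies $\bar Mz=\diag\bar M$. For each of these vectors, Theorem \ref{equi} bounds the probability of being annihilated by $2^{-k}+o(1)$. Thus
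\begin{equation}\label{good}
\P(r,r'\le r_0\text{ and $N$ is not good})\le2p^{r_0}2^{-k}+o(1).
\end{equation}

\begin{lemma}\label{haar}
Let $2j>r_0$. Fix a good $N$, and fix $X_0$ and $Z\in\cS_{2j}$. Let $X_1$ be Haar-uniform. Consider the probability that $\left(\begin{smallmatrix}N&X\\X^\top&Z\end{smallmatrix}\right)$ has cokernel $(H_p,\phi_p)$. It differs from the same probability for a Haar element of $\cS_{2j-r'}$ by at most $p^{r_0-2j}+O(p^{-k})$. The implied constant depends only on $p,m,j,r_0$.
\end{lemma}

\begin{proof}
Let $K',Q'$ be the matrices constructed from $N$ as $K,Q$ were from $M$. By \eqref{schur}, we may replace our matrix by
\[\begin{pmatrix}K'^\top NK'&Y\\Y^\top&Z'\end{pmatrix},\qquad Y=K'^\top X,\quad Z'=Z-X^\top Q'X.\]
In the even case $\diag\bar Q'=0$ by \eqref{char}, so always $Z'\in\cS_{2j}$. We first show that modulo $p^m$, the pair $(Y,Z')$ is $O(p^{-k})$-close to a Haar element of $\Z_p^{r'\times2j}\times\cS_{2j}$.

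Let $x_1,\dots,x_{2j}$ be the columns of $X$. Up to a constant factor, a nontrivial character of the reduction of this group takes the value $\exp(2\pi\mathrm iF/p^m)$ at $(Y,Z')$, where
\[F=\sum_i(K'\xi_i)^\top x_i+\sum_{i\le l}c_{il}\,x_i^\top Q'x_l\]
with coefficients modulo $p^m$. Let $C$ be the symmetric matrix with off-diagonal entries $c_{il}$ and diagonal entries $2c_{ii}$. Let $Q''$ be the lower right $2k\times2k$ block of $Q'$. Its rank modulo $p$ is at least $(r+2k-r')-2r\ge2k-2r_0$.

Suppose that $C\not\equiv0\pmod{p^m}$. The difference $F(X_1+E)-F(X_1)$ is affine in $X_1$, with coefficient matrix $Q''EC$. So for uniform $E$,
\[|\E\exp(2\pi\mathrm iF/p^m)|^2\le\P\big(Q''EC\equiv0\ (\mathrm{mod}\ p^m)\big)\le p^{2r_0-2k}.\]
For the last step, pick $C_{il}\not\equiv0$ and condition on all columns of $E$ except the $i$th. Then the $l$th column of $Q''EC$ is uniform on a coset of size at least $p^{2k-2r_0}$.

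Suppose that $C\equiv0$. If $p$ is odd, or in the even case, the quadratic part is the trivial character of $\cS_{2j}$, so some $\xi_i\ne0$. By (a), the last $2k$ coordinates of $K'\xi_i$ do not all vanish modulo $p^m$, and the mean is $0$. In the remaining case $p=2$ and $c_{ii}\in\{0,2^{m-1}\}$, so
\[F\equiv\sum_i(K'\xi_i+c_{ii}\diag Q')^\top x_i.\]
By (a), (b) and \eqref{char}, the columns of $\bar K'$ and the vector $\diag\bar Q'$ are linearly independent on the last $2k$ coordinates. Again the mean is $0$. Fourier inversion gives the claimed closeness.

So we may take $Y$ and $Z'$ to be independent and Haar-uniform. With probability at least $1-p^{r_0-2j}$, the matrix $\bar Y$ has rank $r'$. Condition on such a $Y$. A change of basis in the last $2j$ coordinates makes $Y=(I\ 0)$ and preserves the law of $Z'$. The block
\[E_0=\begin{pmatrix}K'^\top NK'&I\\I&Z'_{11}\end{pmatrix}\]
is invertible, since $K'^\top NK'\equiv0\pmod p$. Its Schur complement is $Z'_{22}$ minus a symmetric matrix independent of $Z'_{22}$. In the even case that matrix has even diagonal, because $E_0$ does, and hence so does $E_0^{-1}=E_0^{-1}E_0E_0^{-1}$. Thus the Schur complement is Haar-uniform in $\cS_{2j-r'}$.
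\end{proof}

\section{The prime $2$ and the proofs of the main theorems}\label{concl}

For odd $\ell$ and without the pairing, the next lemma is due to Wood; see \cite[Section 8]{Mes}.

\begin{lemma}\label{two}
Let $H_2$ have rank $r\le\ell$. For a Haar symmetric $\ell\times\ell$ matrix over $\Z_2$, conditioning on an even diagonal multiplies the probability that the cokernel is $(H_2,\phi_2)$ by $2^r$ if $r\equiv\ell\pmod2$, and by $0$ otherwise.
\end{lemma}

\begin{proof}
Condition on the reduction modulo $2$, which must have corank $r$. After a change of basis, the reduction is the direct sum of an invertible block and an $r\times r$ zero block. The Schur complement of the first block is twice a Haar symmetric $r\times r$ matrix, whatever the reduction was. So we only need to compare the probabilities of corank $r$.

Forms with a given radical correspond to invertible forms in dimension $\ell-r$. If $\ell-r$ is odd, none of these is alternating. If $\ell-r=2i$, then by \cite{MacW} there are $2^{i(i+1)}\prod_{l=1}^i(2^{2l-1}-1)$ invertible symmetric forms, of which $2^{i(i-1)}\prod_{l=1}^i(2^{2l-1}-1)$ are alternating. This is a proportion $2^{r-\ell}$, while the proportion of alternating matrices among all symmetric ones is $2^{-\ell}$.
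\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}(i)]
Let $\lambda_p$ be the limit of the probability that a Haar element of $\cS_\ell$ has cokernel $(H_p,\phi_p)$. In the even case, the limit is taken along $\ell\equiv n+\tr D\pmod 2$. By \cite[Theorem 2]{CKLPW} and Lemma \ref{two}, these limits exist, and $\prod_p\lambda_p$ is the value claimed in the theorem.

Fix $\eta>0$. By Lemma \ref{tight}, choose $r_0$ so that for large $n$, all coranks of $M$ and $M_1$ are at most $r_0$ with probability at least $1-\eta$. Next choose $j$ so that $p^{r_0-2j}\le\eta$, and so that the Haar probabilities are within $\eta$ of $\lambda_p$ for all admissible $\ell\ge2j-r_0$. By \eqref{parity}, the size $2j-r'$ is admissible. Finally choose $k$ so that the terms depending on $k$ in \eqref{good} and Lemma \ref{haar} are at most $\eta$.

By \eqref{M2}, the event $\cok_\cP M_2\simeq(H,\phi)$ is determined by $(\alpha,\beta,X_1)$. Lemma \ref{indep} lets us replace $X_1$ by an independent uniform matrix over $\cR$. Its components at different primes are independent. Conditioning on $A,\alpha,\beta$ and applying Lemma \ref{haar} at each prime, we get
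\[\P\big(\cok_\cP M_2\simeq(H,\phi)\big)=\prod_{p\in\cP}\lambda_p+O(|\cP|\eta)+o(1).\]
The law of $M_2$ is $o(1)$-close to that of $M$, and $\eta$ was arbitrary.
\end{proof}

Part (ii) is proved in the next section. The following deductions apply to both models. Let $g\in GL_n(\Z)$ have columns $e_1,\dots,e_{n-1},\one$.

\begin{proof}[Proof of Theorems \ref{und} and \ref{dir}]
Take $D=-dI-e_ne_n^\top$. Then $M\one=M^\top\one=-e_n$ and $-g^\top Mg=\Delta\oplus(1)$. Modulo $2$ we have $\diag M\equiv d\one+e_n$. So in the undirected model with $2\in\cP$, the matrix $M$ has even type exactly when $d$ is even, and then $\tr D$ is odd. The limits are invariant under $\phi\mapsto-\phi$, so Theorem \ref{gen} gives both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Let $A'$ be $A$ without its last row and column. Then $g^\top Ag=\left(\begin{smallmatrix}A'&d\one\\d\one^\top&nd\end{smallmatrix}\right)$. Fix an odd prime $p$, and define $M$ by
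\[
g^\top Mg=\begin{pmatrix}A'-\frac dnJ&0\\0&1\end{pmatrix}\ \text{ if }\frac dn\in\Z_p,\qquad g^\top Mg=\begin{pmatrix}A'&\one\\\one^\top&n/d\end{pmatrix}\ \text{ otherwise.}
\]
In both cases $M-A$ is deterministic and $\{p\}$-integral, and $M$ is singular exactly when $A$ is. The last column and row of $g^\top Mg$ are nonzero modulo $p$, hence so are $M\one$ and $M^\top\one$. Theorem \ref{gen} with $H=0$ gives $\P(\det A\ne0)\ge\prod_{i\ge1}(1-p^{-i})-o(1)$. Now let $p\to\infty$.
\end{proof}

\begin{remark}
The proof also gives Theorem \ref{gen}(i), and hence the pairing, in the matching model of \cite{Mes}, for all $d\ge3$. Condition on all but three matchings and absorb them into $D$. Define a switching to be a pair of distinct edges of the first matching, each with an orientation. In Lemma \ref{sparse}, colour each edge by its matching. A set $F$ of at most $n/10$ coloured edges is present with probability at most $(2/n)^{|F|}$, and there are three times as many candidate edges, which only changes $C_0$. In Lemma \ref{spread}, a labelling is consistent with probability at most $n^{O(1)}\exp(-\frac n2\sum_i\En(X_0,X_i))$, which leads to the same $\Phi$. Everything else is unchanged up to constants.
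\end{remark}

\section{Directed graphs: the changes in the proof}\label{directed}

We now prove Theorem \ref{gen}(ii). Note that $A^\top$ has the same law as $A$, and that the switchings of $A$ and $A^\top$ correspond, with the same vertex sets.

\begin{lemma}[The analogue of Theorem \ref{equi}]\label{equid}
Theorem \ref{equi}(i) holds when the condition on $x,y$ is that they are not both zero and that $M^\top x$ and $My$ are supported on $T$.
\end{lemma}

\begin{proof}
Let $V$ and $V'$ be generated by the entries of $x$ and of $y$. The proof of Lemma \ref{const} applies without change to $M$ and to $M^\top$. So, as before, $x\in V^n$ and $y\in V'^n$ are $\varepsilon$-spread. It remains to show that $(x_a,y_b,x_{a'},y_{b'})$ is asymptotically uniform on $(V\times V')^2$. For $d\to\infty$, the union bound of Lemma \ref{spread} shows that both empirical laws are nearly uniform, and Lemma \ref{sw}(ii) applies.

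For constant $d$, match the $nd$ outgoing half-edges uniformly to the $nd$ incoming ones. Again the result is simple with probability bounded away from $0$, and is then uniform. Let $(X_0,Y_1,\dots,Y_d)$ record $x$ at a uniform vertex and $y$ at its out-neighbours. Let $(Y_0,X_1,\dots,X_d)$ record $y$ at a uniform vertex and $x$ at its in-neighbours. The law $\lambda$ of $(x_a,y_b)$ on a uniform arc is the average of the laws of $(X_0,Y_i)$, and also of the laws of $(X_i,Y_0)$. A labelling of all the half-edges is consistent with probability
\[\frac{\prod_{g,h}(nd\lambda(g,h))!}{(nd)!}\le n^{O(1)}e^{-nd\En(\lambda)}.\]
So the count in Lemma \ref{spread} now gives the exponent
\begin{multline*}
\En(X_0)+\En(Y_0)+\En(Y_1,\dots,Y_d\mid X_0,Y_\Sigma)+\En(X_1,\dots,X_d\mid Y_0,X_\Sigma)\\-\frac12\sum_{i=1}^d\big(\En(X_0,Y_i)+\En(X_i,Y_0)\big).
\end{multline*}
Two applications of Lemma \ref{ent}, with defects $\iota$ and $\iota'$, bound this by $-(d/2-1)(\iota+\iota')$. They also show that it vanishes only if $\lambda$ is uniform. We conclude by compactness as before.
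\end{proof}

By the Smith normal form, there are invertible matrices $(B\ K)$ and $(\tilde B\ \tilde K)$ with
\[(\tilde B\ \tilde K)^\top M(B\ K)=\tilde B^\top MB\oplus\tilde K^\top MK,\]
where the first block is invertible, and the second has size $r$ and vanishes modulo $p$. Put $Q=B(\tilde B^\top MB)^{-1}\tilde B^\top$. In place of \eqref{solve}, $\tilde K^\top w\equiv0$ implies $MQw\equiv w$, and $K^\top w\equiv0$ implies $M^\top Q^\top w\equiv w$.

If $\tilde K^\top u$ and $K^\top v$ are nonzero modulo $p$, then adding $uv^\top$ lowers the corank by one. By Lemma \ref{equid}, for $r\ge r_1$ this fails with probability at most $2p^{-r_1}+o(1)$. The last step in the proof of Lemma \ref{tight} then gives $\P(r\ge r_1+1)\le4p^{-r_1}+o(1)$.

Let $U_i$ and $V_i$ collect the vectors $u_\sigma$ and $v_\sigma$ of round $i$. Then $M+U_1V_1^\top+U_2V_2^\top$ has the same cokernel as $\left(\begin{smallmatrix}N&X\\Y^\top&Z\end{smallmatrix}\right)$, where $Z=-I-V_2^\top QU_2$ and
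\[
N=\begin{pmatrix}\tilde K^\top MK&\tilde K^\top U_1\\V_1^\top K&-I-V_1^\top QU_1\end{pmatrix},\quad X=\begin{pmatrix}\tilde K^\top U_2\\-V_1^\top QU_2\end{pmatrix},\quad Y=\begin{pmatrix}K^\top V_2\\-U_1^\top Q^\top V_2\end{pmatrix}.
\]
Also, $N$ has the same cokernel as $M+U_1V_1^\top$. Write $X_0,Y_0$ for the upper blocks and $X_1,Y_1$ for the lower ones.

Lemma \ref{indep} holds for the pair $(X_1,Y_1)$, with $\beta$ recording $(X_0,Y_0,Z)$. Indeed, a nontrivial character is given by $k\times j$ matrices $C,C'$, not both zero. The factors in \eqref{cs} become $|\E_\sigma\psi(u_\sigma^\top x_i+v_\sigma^\top y_i)|$, where $x_i$ and $y_i$ are the columns of $Q^\top(V_1-V_1')C$ and $Q(U_1-U_1')C'$. When $\alpha=\alpha'$, the vectors $M^\top x_i$ and $My_i$ are the columns of $(V_1-V_1')C$ and $(U_1-U_1')C'$. So Lemma \ref{equid} applies.

Call $N$ good if $r,r'\le r_0$ and condition (a) holds for both $N$ and $N^\top$. Then \eqref{good} follows from Lemma \ref{equid}. Fix a good $N$, with associated matrices $K',\tilde K',Q'$, and let $X_1,Y_1$ be Haar-uniform. We claim that
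\[(\tilde K'^\top X,\ Y^\top K',\ Z-Y^\top Q'X)\]
is $O(p^{-k})$-close to uniform modulo $p^m$. Consider a nontrivial character, with coefficient matrix $C$ on the last component. If $C=0$, its mean is $0$ by goodness. Otherwise, the average over $Y_1$ vanishes unless $Q''X_1C^\top$ takes one prescribed value, where $Q''$ is the lower right $k\times k$ block of $Q'$. This has probability at most $p^{2r_0-k}$, which proves the claim.

With probability at least $1-2p^{r_0-j}$, Haar matrices in the first two components both have rank $r'$ modulo $p$. Column and row operations turn them into $(I\ 0)$ and its transpose. As in Lemma \ref{haar}, the Schur complement is then a Haar matrix of size $j-r'$. Choosing $r_0$, $j$ and $k$ in this order as in Section \ref{concl}, and using \cite{FW}, we obtain Theorem \ref{gen}(ii). \qed

\section{Estimates for unlikely events}\label{bounds}

This section treats both models, and uses none of the results above.

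\subsection{The proof of Lemma \ref{sparse}}

Here $d\le c_0n<n/20$. We start with a standard switching bound (see \cite{McKay}): a set $F$ of at most $n/10$ edges is present with probability at most $(2d/n)^{|F|}$. Indeed, let $ab\notin F$. A graph containing $F$ and $ab$ has at least $nd-2|F|-4d-2d^2\ge nd/2$ switchings $(a,b,a',b')$ with $a'b'\notin F$. Each produces a graph containing $F$, and any graph is produced at most $d^2$ times. So, given that $F$ is present, $ab$ is present with probability at most $2d/n$. The bound follows by induction.

We may assume that $|\supp w|\le t$, since otherwise $Ay\ne w$. Let $s=|S|$ and $Z=S\cup\supp w$. Suppose that $Ay=w$. Let $F$ be the set of edges ending in $S$, and let $U$ be the set of their endpoints outside $Z$. Write $f=|F|$ and $u=|U|$. Each vertex of $U$ sends at least two edges to $S$, because $w$ vanishes there. For digraphs, $f=t$ and $u\le t/2$. For graphs, if $S$ spans $i$ edges, then $f=t-i$ and $u\le(t-2i)/2$. In both cases
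\[t/2+u\le f\le t\quad\text{and}\quad|Z\cup U|\le2t.\]
Given $u$ and $f$, the number of pairs $(U,F)$ is at most
\[\binom nu\binom{2st}f\le e^t(n/t)^u(4es)^f.\]
Since $|F\cap F_0|\le|S\cap T|$, the set $F\cup F_0$ is present with probability at most $(2d/n)^{|F_0|+f}n^{|S\cap T|}$. Moreover,
\[e^t(n/t)^u(4es)^f(2d/n)^f=e^t(8e)^f(t/n)^{f-u}\le(8e^2)^t(t/n)^{t/2}.\]
Summing over at most $(t+1)^2\le4^t$ pairs $(u,f)$ gives the lemma. \qed

\subsection{Reshuffling pairs of columns}

Let $\Omega$ be the set of adjacency matrices in our model. Let $\omega$ be a set of disjoint pairs of vertices, with union $R$. Given $A\in\Omega$, form a random matrix $A^*$ as follows. Independently for each $x\notin R$ and $\{z,z'\}\in\omega$, exchange $A_{xz}$ and $A_{xz'}$ with probability $1/2$. In the undirected model, exchange the transposed entries at the same time. We write $\P^*$ for this randomness. The matrix $A^*$ need not be regular.

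We choose $\omega$ at random, depending on a set $S$ of size $s$ and a number $0<\theta\le1/3$. Take $\lfloor n/4\rfloor$ disjoint pairs uniformly. Keep each of them independently, at the rate that makes any given pair survive with probability $\theta/n$. Then discard the pairs that miss $S$. For $l=\lfloor n/4\rfloor$ we have $(l-1)/\binom{n-2}2\le l/\binom n2$. So two distinct pairs both lie in $\omega$ with probability at most $(\theta/n)^2$. In particular, the number of pairs of $\omega$ in a fixed family has variance at most its mean.

Let $A(R)$ be the number of ones of $A$ in $R\times R$, and let $p_x=\P(x\in R)$. Then $p_x\le\theta$ on $S$, and $p_x\le\theta s/n$ elsewhere. Using $\sum_{x,z}A_{xz}p_xp_z\le d\sum_xp_x^2$, we get
\begin{equation}\label{inside}
\E|\omega|\le\theta s,\qquad\E A(R)\le2\E|\omega|+\sum_{x,z}A_{xz}p_xp_z\le2\theta s+2\theta^2sd.
\end{equation}

\begin{lemma}\label{shuffle}
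For any set $\cE$ of matrices that meets $\Omega$,
\[
-\log\P(A\in\cE)\ge\min_{A\in\cE\cap\Omega}\E_\omega\big[-\log\P^*(A^*\in\cE)\big]-\theta s\big(\log(2d+1)+2\big)-2\theta^2sd.
\]
\end{lemma}

\begin{proof}
Fix $\omega$. The exchanges generate a group, and $A^*$ is uniform on the orbit of $A$. The orbits partition $\Omega$ into classes. Let $f(A)$ be the proportion of the class of $A$ that lies in $\cE$. Then $f(A)\le\P^*(A^*\in\cE)/\P^*(A^*\in\Omega)$. The mean of $1/f$ over $\cE\cap\Omega$ is at most $|\Omega|/|\cE\cap\Omega|$. By Jensen's inequality, $-\log\P(A\in\cE)$ is at least the mean of $-\log f$ over $\cE\cap\Omega$.

For $\{z,z'\}\in\omega$, let $i$ and $i'$ count the rows outside $R$ with patterns $(1,0)$ and $(0,1)$ in these two columns. The two column sums are preserved with probability
\[\binom{i+i'}i2^{-i-i'}\ge\frac{2^{-|i-i'|}}{2d+1}.\]
Both column sums of $A$ equal $d$, so $|i-i'|$ is at most the number of ones in $R\times\{z,z'\}$. Hence $\P^*(A^*\in\Omega)\ge(2d+1)^{-|\omega|}2^{-A(R)}$. Now average over $\omega$ and use \eqref{inside}.
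\end{proof}

\subsection{The proof of Lemma \ref{large}}

We need a simple count. Suppose that all level sets of a function $f$ on $[n]$ have size at most $n-s_0$. Then for every $A\in\Omega$ and every $x$,
\begin{equation}\label{count}
|\{(z,z'):A_{xz}=1,\ A_{xz'}=0,\ f(z)\ne f(z')\}|\ge s_0d/4.
\end{equation}
To see this, let $c$ be a most frequent value of $f$ on $\{z':A_{xz'}=0\}$. If $f\ne c$ at $s_0/2$ or more points of this set, then each of the $d$ choices of $z$ has at least $s_0/2$ partners. Otherwise at least $s_0/2$ choices of $z$ have $f(z)\ne c$, and each has at least $(n-d)/2\ge d/2$ partners.

(i) Take $S=[n]$ and $\theta=d^{-2/3}$. The subtracted terms in Lemma \ref{shuffle} are then $o(n)$. Fix any $A\in\Omega$. Let $N_{x,\chi}$ count the pairs $\{z,z'\}\in\omega$ with $A_{xz}\ne A_{xz'}$ and $\chi(q_z)\ne\chi(q_{z'})$. The coordinates $(A^*q)_x$ for $x\notin R$ are independent. Each is a constant plus independent terms that are uniform on $\{q_z,q_{z'}\}$, one for every pair with $A_{xz}\ne A_{xz'}$. By Fourier inversion, there is a $\kappa\in(0,1)$ depending only on $V$ such that
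\[\P^*((A^*q)_x=w_x)\le\rho_x:=|V|^{-1}\sum_\chi\kappa^{N_{x,\chi}}\in[|V|^{-1},1].\]
For nontrivial $\chi$, \eqref{count} gives $\E N_{x,\chi}\ge\varepsilon d^{1/3}/4\to\infty$. By Chebyshev's inequality, $\E[-\log\rho_x]=\log|V|-o(1)$ uniformly. Hence
\[\E_\omega[-\log\P^*(A^*q=w)]\ge\sum_x\E[-\log\rho_x]-\E|R|\log|V|=n\log|V|-o(n),\]
and Lemma \ref{shuffle} applies.

(ii) Take $S=\supp y$, $\lambda=c_0/100$ and $\theta=\lambda n/(sd)\le1/100$. Let $N_x$ count the pairs of $\omega$ with $A_{xz}\ne A_{xz'}$ and $y_z\ne y_{z'}$. Every pair with $y_z\ne y_{z'}$ meets $S$. So \eqref{count} with $s_0=s$ gives $\E N_x\ge\lambda/4$, and the second moment bound gives
\[\P(N_x\ge1)\ge\frac{\E N_x}{1+\E N_x}\ge\frac\lambda5.\]
If $x\notin R$ and $N_x\ge1$, then $\P^*((A^*y)_x=w_x)\le1/2$. Also $\E|R|\le2\theta s=2\lambda n/d$. For large $n$, Lemma \ref{shuffle} yields
\[-\log\P(Ay=w)\ge\lambda n\Big(\frac{\log2}5-2\theta-o(1)\Big)\ge\frac{\lambda n}{10}.\]

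(iii) Fix $0<\eta<1$. Let $X\subset[n]$, and let $h\in\{0,\dots,d\}^n$ have mean $\bar h=d|X|/n$ and satisfy $\sum_z(h_z-\bar h)^2\ge\eta nd^2$. We bound the probability of $\cE=\{A:A^\top1_X=h\}$, taking $S=[n]$ and $\theta=\eta/24$.

For $\{z,z'\}\in\omega$, the sum $\sum_{x\in X}(A^*_{xz}-A^*_{xz'})$ is a constant $c$ plus at most $2d$ independent uniform signs. Here $|c|$ is at most the number of ones in $R\times\{z,z'\}$. By Hoeffding's inequality, this sum equals $h_z-h_{z'}$ with probability at most
\[\exp\Big(-\frac{(h_z-h_{z'}-c)^2}{4d}\Big)\le\exp\Big(-\frac{(h_z-h_{z'})^2}{4d}+\frac{|c|}2\Big).\]
Different pairs are independent, and $\sum_{z<z'}(h_z-h_{z'})^2=n\sum_z(h_z-\bar h)^2$. So
\[\E_\omega[-\log\P^*(A^*\in\cE)]\ge\theta\eta nd/4-\E A(R)/2.\]
By \eqref{inside} and Lemma \ref{shuffle},
\[-\log\P(A\in\cE)\ge\theta nd\big(\eta/4-3\theta-o(1)\big)=\theta nd\big(\eta/8-o(1)\big).\]
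There are at most $2^n(d+1)^n=e^{o(nd)}$ pairs $(X,h)$. So, by Cauchy--Schwarz, whp $\|(A-\frac dnJ)^\top1_X\|_1\le\sqrt\eta\,nd$ for every $X$. Any $f$ with $\|f\|_\infty\le1$ is a combination, with coefficients $\pm1,\pm\mathrm i$, of four averages of indicator vectors. Hence $|f^\top(A-\frac dnJ)g|\le4\sqrt\eta\,nd$ whenever $\|f\|_\infty,\|g\|_\infty\le1$. As $\eta$ was arbitrary, this proves (iii). \qed

\end{document}
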